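\documentclass[a4paper,10pt]{article}
\usepackage[margin=0.85in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\im}{\mathrm{i}}
\newcommand{\pa}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\sH}{\mathsf H}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\imag}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

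\title{Stability and modulational instability of Crapper's capillary waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the two-dimensional stability of Crapper's explicit capillary waves on deep water at every amplitude, including the overhanging range. We prove that each of them is modulationally unstable. For small Floquet exponent $\mu$, one pair of eigenvalues has real part of order $\mu$ at all amplitudes. A second pair is purely imaginary below an explicit critical amplitude, and has real part of order $\mu^{3/2}$ above it. No Floquet exponent carries more than two unstable eigenvalues.

Under perturbations of their own period, all Crapper waves are stable, both spectrally and nonlinearly. They are the unique minimizers of the energy at fixed momentum, and a solution that starts near one of them in the energy norm stays near its translates for as long as it exists. This decides between the conflicting numerical results of Hogan and of Tiron and Choi, in favor of the latter.
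\end{abstract}

\tableofcontents

\section{Introduction}

In 1957 Crapper \cite{Cr} found that periodic traveling waves on deep water have a closed form when surface tension is the only restoring force. Choose units in which the density and the surface tension equal $1$ and the wavelength is $2\pi$. The profile is then the curve
\begin{equation}\label{crapper}
z_A(\xi)=\xi+2\im W_A(\xi),\qquad W_A(\xi):=\frac{1-Ae^{-\im\xi}}{1+Ae^{-\im\xi}},\qquad 0<A<1,
\end{equation}
and it travels with speed $c>0$ given by
\[
c^2=\beta:=\frac{1-A^2}{1+A^2}.
\]
The profile overhangs for $A>\sqrt2-1$ and touches itself at $A_*\approx0.455$. For larger $A$ it still solves the equations in conformal variables, and our results include those values.

These waves underlie much of what is known about overhanging water waves. Kinnersley \cite{Kin} extended them to finite depth. Okamoto and Sh\=oji \cite{OS} proved that no secondary branch bifurcates from them. They persist under weak gravity \cite{AAW,CEG}, and the same profiles bound flows of constant vorticity \cite{HWh}.

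\paragraph{Stability of Crapper waves.}
At finite amplitude the problem has been studied formally and numerically. Lighthill \cite{Li} applied Whitham's modulation theory to these waves, and Chen and Saffman \cite{CS} computed their three-dimensional instabilities. For perturbations with the period of the wave, Hogan \cite{Ho} reported two ranges of unstable amplitudes. Tiron and Choi \cite{TC} repeated the computation and found stability at all amplitudes, together with instability under longer perturbations. Shelton and Rook \cite{SR} recently computed the spectra of large waves with both gravity and surface tension. The rigorous spectral results for periodic waves with surface tension that we know \cite{HY,SW,HM,HW,HMPS} all require small amplitude.

In the moving frame, the equations linearized at \eqref{crapper} have a solution $e^{\lambda t+\im\mu\xi}h(\xi)$, with $h$ of period $2\pi$, exactly when $\lambda$ is an eigenvalue of the Hamiltonian operator $\cL_\mu=\cJ\cB_\mu$ defined in \eqref{L}. The \emph{Krein signature} of an eigenvector $h$ is the sign of $(\cB_\mu h,h)$. Set
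\begin{equation}\label{sigma}
\sigma:=4\beta-1-\frac2\beta,\qquad A_c:=\Big(\frac{6-\sqrt{33}}{3}\Big)^{1/2}\approx0.292 .
\end{equation}
Then $\sigma>0$ for $A<A_c$ and $\sigma<0$ for $A>A_c$.

\begin{itemize}
\item \textbf{Notation.} We write $\av f$ for the mean over a period, $(f,g):=\av{f\bar g}$, $D:=-\im\pa_\xi$ and $\|f\|_{1/2}^2:=(|D|f,f)$. Constants may depend on $A$.
\end{itemize}

\begin{theorem}\label{thm:mod}
Let $0<A<1$. For all sufficiently small $\mu>0$, the operator $\cL_\mu$ has the eigenvalues
\begin{equation}\label{lambda1}
\lambda_1^\pm=\frac{c\,\beta}{3+\beta^2}\Big(\pm\sqrt{3(1-\beta^2)}-2\im\beta\Big)\mu+\cO(\mu^2).
\end{equation}
In particular every Crapper wave is modulationally unstable. If $A\ne A_c$, it also has the eigenvalues
\begin{equation}\label{lambda0}
\lambda_0^\pm=\im c\mu\pm\sqrt{-\sigma}\,\mu^{3/2}+\cO(\mu^2).
\end{equation}
For $A<A_c$ these two are purely imaginary and have opposite Krein signatures.
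\end{theorem}

The second result controls the rest of the spectrum.

\begin{theorem}\label{thm:count}
Let $0<A<1$, and let $k(\mu)$ be the number of eigenvalues of $\cL_\mu$ with positive real part, counted with algebraic multiplicity. Then $k(\mu)\le2$ for every $\mu\in(0,1)$, and these eigenvalues lie in a disc independent of $\mu$. For small $\mu>0$ we have $k(\mu)=1$ if $A<A_c$, and $k(\mu)=2$ if $A>A_c$.
\end{theorem}

We turn to perturbations of period $2\pi$. A state of the fluid is a pair $(W,\psi)$, where $W^2$ is the derivative of the conformal map onto the fluid and $\psi$ is the velocity potential on the surface. The energy $E$ and the momentum $I$ are given in \eqref{EI}. Let $(W_A,\psi_A)$ be the Crapper wave and $I_A$ its momentum. The distance to its translates in the energy norm is
\[
d_A(W,\psi):=\inf_{a\in\mathbb R}\big(\|W-W_A(\cdot+a)\|_{L^2}+\|\psi-\psi_A(\cdot+a)\|_{1/2}\big).
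\]

\begin{theorem}\label{thm:stab}
Let $0<A<1$.
\begin{itemize}
\item[(i)] Every nonzero eigenvalue of $\cL_0$ is purely imaginary and semisimple, with positive Krein signature.
\item[(ii)] Among all states with momentum $I_A$, the energy is minimized by the translates of $(W_A,\psi_A)$ and by no other state.
\item[(iii)] There are $\delta,C>0$ such that every $2\pi$-periodic classical solution with $d_A(W(0),\psi(0))\le\delta$ satisfies
\[
d_A(W(t),\psi(t))\le C\,d_A(W(0),\psi(0))
\]
throughout its interval of existence.
\end{itemize}
\end{theorem}

Nonlinear stability survives weak gravity. Families of the following kind, overhanging ones among them, are constructed in \cite{AAW}.

\begin{corollary}\label{cor:g}
Let $0<A<A_*$. Let $(W_g,\psi_g)$ be smooth $2\pi$-periodic traveling waves with gravity $g>0$ that converge to $(W_A,\psi_A)$ in the energy norm as $g\to0$. For small $g$ they are orbitally stable in that norm, within the class of $2\pi$-periodic classical solutions.
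\end{corollary}

Three comments are in order.

\smallskip\noindent\emph{1. The two instabilities.}
The pair \eqref{lambda1} is the one predicted by Whitham's theory, whose averaged Lagrangian is explicit here \cite{Li}. The pair \eqref{lambda0} describes long undulations of the mean surface, with $\sigma$ acting as their surface tension. For a small wave of amplitude $\epsilon=4A$ one has $\sigma\approx1-\frac34\epsilon^2$, and the correction is the radiation stress of \cite{LHS}. Beyond $A_c$ this stress exceeds the tension, and the mean surface buckles. The corresponding ratio of height to wavelength is about $0.406$, well before the wave overhangs. We are not aware of an earlier mention of this threshold.

\smallskip\noindent\emph{2. Nonlinear stability.}
The proof of Theorem \ref{thm:stab}(iii) uses only that $I$ is conserved and that $E$ does not increase. It needs no bound in a stronger norm. A small $d_A$ means that the surface is close to a translate of \eqref{crapper} in $W^{1,1}$, and hence uniformly.

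\smallskip\noindent\emph{3. What is not proved.}
We do not determine the second pair at $A=A_c$, nor the full set of unstable Floquet exponents. We do not address global existence.

\smallskip\noindent\textbf{Strategy of the proof.}
The spectral argument resembles in outline the scheme that Hsiao, Maspero, Pasquali and Sun \cite{HMPS} used for Wilton ripples, building on \cite{BMV}. One reduces the problem to the eigenvalues near the origin and decouples the pairs whose leading terms differ. A discriminant then decides whether each pair leaves the imaginary axis, and the sign of the quadratic form of $\cB_\mu$ excludes other instabilities. We carry out the reduction on a scalar quadratic pencil, by the Lyapunov--Schmidt method.

In \cite{HMPS} the reduced matrix comes from an expansion in the amplitude. Here we compute it exactly. The correctors are obtained by differentiating the wave along its symmetries, a standard device in modulation theory \cite{BNR}. The Morse index of $\cB_\mu$ comes from an operator that can be diagonalized by hand.

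The nonlinear result rests on a sharp inequality between the length of a periodic curve and its added mass, Lemma \ref{lem:iso}. Its proof is Carleman's argument for the isoperimetric inequality \cite{Car}, see also \cite{Bur}, with a different weight on the constant term. We observe that its extremals are exactly Crapper's profiles.

\paragraph{Comparison with earlier stability results.}
Spectral instability has been proved for small Stokes waves \cite{BMV}, for small gravity--capillary waves \cite{HY,SW,HM,HW}, and for small Wilton ripples \cite{HMPS}. For steep gravity waves, \cite{DMP} derives normal forms for the bifurcations of the spectrum near the origin. Energetic stability is known for small solitary waves, under an a priori bound in a stronger norm \cite{Mi,Buf}. To our knowledge, no overhanging water wave had been proved stable.

\section{Crapper waves and their linearized operator}

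\noindent\textbf{The water waves equations.}
The fluid lies below a smooth $2\pi$-periodic curve, which need not be a graph. Its velocity is $\nabla\Phi$, where $\Phi$ is harmonic and periodic and $\nabla\Phi\to0$ at infinite depth. The curve moves with the fluid, and on it
\[
\Phi_t+\tfrac12|\nabla\Phi|^2=\kappa,
\]
where $\kappa$ is the curvature, positive in the troughs.

Let $z$ be a conformal map from $\{\imag\xi<0\}$ onto the fluid, with $z-\xi$ periodic and bounded. Since $z'$ has no zeros, we can write
\[
z'=W^2,\qquad W=1+\sum_{k\ge1}W_ke^{-\im k\xi}.
\]
On the real axis put $z=x+\im y$, $J:=|z'|$, $\log z'=\tau+\im\theta$ and $\psi:=\Phi\circ z$. Let $X$ be $x-\xi$ minus its mean. Then $\kappa=\theta'/J$.

Let $\sH:=-\im\sgn(D)$, with $\sgn0=0$, so that $\pa_\xi\sH=|D|$. If $f,n$ are real and $f+\im n$ has only nonpositive frequencies, then
\begin{equation}\label{conj}
\sH n=f-\av f,\qquad \sH f=\av n-n,\qquad f'=|D|n,\qquad n'=-|D|f .
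\end{equation}
The energy and the horizontal momentum per unit length are
\begin{equation}\label{EI}
E=\tfrac12\|\psi\|_{1/2}^2+\Lambda,\qquad \Lambda:=\av{|W|^2}-1,\qquad I=\av{y\psi'}=(|D|X,\psi).
\end{equation}
Classical solutions conserve both \cite{BO}. We call $\fm:=\|X\|_{1/2}^2$ the added mass.

\paragraph{Crapper waves.}
Until Section \ref{sec:nonlin} all these quantities refer to the wave \eqref{crapper}. One checks that
\begin{equation}\label{riccati}
W'=\tfrac\im2(1-W^2),\qquad W+\overline W=\beta(1+|W|^2).
\end{equation}
The first identity gives $z'=W^2$. Together they give $\theta'=\re(W^{-1}-W)=\frac\beta2(J^{-1}-J)$, that is
\begin{equation}\label{bern}
\cR:=-\kappa+\tfrac\beta2(J^{-2}-1)=0 .
\end{equation}
This is Bernoulli's condition for $\psi_A:=cX$. Indeed, in the moving frame the complex potential is $-c\xi$, and the fluid moves along the surface to the left with speed $q=c/J$. Translations of the curve will produce the two functions
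\begin{equation}\label{nhnv}
n_h:=\imag u=-y'/J^2,\qquad n_v:=\re u=x'/J^2,\qquad\text{where } u:=1/z'.
\end{equation}
The first is odd, the second is even, and $\av{n_v}=\av{J^2n_v}=1$.

\paragraph{Linearization.}
Let $N$ be the normal displacement of the surface, $\varphi$ the perturbation of the potential, and $\pa_l=J^{-1}\pa_\xi$ the arclength derivative. The curvature changes by $N_{ll}+\kappa^2N$, and the outward derivative of the steady pressure is $-q^2\kappa$. The linearized boundary conditions are therefore (compare \cite{BHL})
\[
N_t-(qN)_l=J^{-1}|D|\varphi,\qquad \varphi_t-q\varphi_l=N_{ll}+(\kappa^2-q^2\kappa)N .
\]
By \eqref{bern}, $q^2\kappa-\kappa^2=\frac14(q^4-c^4)$. Writing $N=Jn$, we define
\begin{equation}\label{A}
\cA n:=J^2\big(-N_{ll}+(q^2\kappa-\kappa^2)N\big)=-J\big(J^{-1}(Jn)'\big)'+\tfrac{\beta^2}4(J^{-1}-J^3)n,\qquad \cS:=\cA-\beta|D| .
\end{equation}
The unknown $h:=(JN,\varphi)=(J^2n,\varphi)$ puts the system in Hamiltonian form.

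\paragraph{Bloch--Floquet expansions.}
A subscript $\mu\in[0,1)$ means that $D$ is replaced by $D_\mu:=D+\mu$. We obtain
\begin{equation}\label{L}
\cL_\mu=\cJ\cB_\mu,\qquad \cJ:=\begin{bmatrix}0&1\\-1&0\end{bmatrix},\qquad
\cB_\mu:=\begin{bmatrix}J^{-2}\cA_\mu J^{-2}&-\im cJ^{-2}D_\mu\\ \im cD_\mu J^{-2}&|D_\mu|\end{bmatrix}.
\end{equation}
By ellipticity, $\cL_\mu-\lambda:H^2\times H^1\to L^2\times L^2$ is Fredholm of index zero. So the spectrum consists of eigenvalues, and generalized eigenvectors are smooth. Completing the square gives
\begin{equation}\label{square}
(\cB_\mu h,h)=(\cS_\mu n,n)+\big\||D_\mu|^{1/2}(\varphi-c\sH_\mu n)\big\|_{L^2}^2,\qquad h=(J^2n,\varphi).
\end{equation}

Let $0<\mu<1$ and write $\lambda=\im\mu s$. The first row of $\cL_\mu h=\lambda h$ reads
\begin{equation}\label{phi}
\varphi=c\sH_\mu n+\lambda|D_\mu|^{-1}J^2n .
\end{equation}
The second row then becomes $T(\mu,s)n=0$, where
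\begin{equation}\label{T}
T(\mu,s):=\cS_\mu+c\mu s\big(J^2\sgn(D_\mu)+\sgn(D_\mu)J^2\big)-\mu^2s^2J^2|D_\mu|^{-1}J^2 .
\end{equation}
Let $\Pi_0f:=\av f$, and let $|D|^{-1}$ vanish on constants. We have $\sgn(D_\mu)=\im\sH+\Pi_0$, $|D_\mu|=|D|+\mu\sgn(D_\mu)$ and $\mu^2|D_\mu|^{-1}=\mu\Pi_0+\mu^2|D|^{-1}+\cO(\mu^3)$. Hence $T:H^2\to L^2$ extends analytically to $|\mu|<1$ and $s\in\mathbb C$. It is self-adjoint for real $(\mu,s)$, and $T=\cS+\mu T_1+\mu^2T_2+\cO(\mu^3)$ with
\begin{equation}\label{T12}
T_1=\im(\cT_0+cs\,\cT_1)-(c-sJ^2)\Pi_0(c-sJ^2),\qquad T_2=J-s^2J^2|D|^{-1}J^2 .
\end{equation}
Here
\[
\cT_0n:=-(Jn)'-Jn'-\beta\sH n,\qquad \cT_1:=J^2\sH+\sH J^2
\]
are real antisymmetric operators. The eigenvalues near the origin are governed by the following matrix.

\begin{theorem}\label{thm:matrix}
There is a $2\times2$ matrix $\mathsf M(\mu,s)$, analytic for $|s|<2$ and small $|\mu|$ and Hermitian for real $(\mu,s)$, with the following property. For small $\mu>0$, the number $\im\mu s$ is an eigenvalue of $\cL_\mu$ if and only if $\det\mathsf M(\mu,s)=0$. Moreover
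\begin{equation}\label{M}
\mathsf M=\begin{pmatrix}\mu^2\,\mathsf p(s)&0\\0&-\mu(s-c)^2+\mu^2\sigma\end{pmatrix}
+\mu^2(s-c)\begin{pmatrix}0&\cO(1)\\\cO(1)&\cO(1)\end{pmatrix}+\cO(\mu^3),
\end{equation}
where $\sigma$ is given by \eqref{sigma} and
\begin{equation}\label{p}
\mathsf p(s):=\Big(2+\frac6{\beta^2}\Big)s^2+8cs+2\beta .
\end{equation}
\end{theorem}

\section{Kernel and Morse Index of $\cS_\mu$}

The residual $\cR$ in \eqref{bern} is a local expression in the parametrized curve $z$. We begin with two formulas for its variation at fixed $\beta$.

\begin{lemma}\label{lem:local}
Let $f,n$ be smooth real functions on $\mathbb R$, not necessarily periodic. Under the variation $\delta z=z'(f+\im n)$,
\begin{equation}\label{local}
J^2\delta\cR=\cA n-\beta f'=-J\big(\delta\theta'+\beta\cosh\tau\,\delta\tau\big),\qquad \delta\tau+\im\,\delta\theta=\frac{(z'(f+\im n))'}{z'} .
\end{equation}
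\end{lemma}

\begin{proof}
With $N=Jn$ we have $\delta\kappa=N_{ll}+\kappa^2N+f\kappa'$ and $\delta\tau=f'+\tau'f-\kappa N$. Thus
\[
\delta\cR=-\delta\kappa-q^2\delta\tau=-N_{ll}+(q^2\kappa-\kappa^2)N-q^2f'+f\cR' .
\]
The first formula follows because $\cR\equiv0$. The second follows by varying $J\cR=-\theta'-\beta\sinh\tau$.
\end{proof}

The next lemma diagonalizes the operator $\cK:=|D|-\beta\cosh\tau$. The method is familiar from the Benjamin--Ono and Peierls--Nabarro equations, see \cite{To}. The case $\mu=0$ is the nondegeneracy result of \cite{OS}.

\begin{lemma}\label{lem:K}
On functions with frequencies in $\mu+\mathbb Z$, the operator $\cK$ is injective if $0<\mu<1$. If $\mu=0$, its kernel is spanned by $\tau'$.
\end{lemma}

\begin{proof}
Put $\rho:=A^2$ and $Z:=e^{2\im\xi}$. From $J=(1+\rho-2A\cos\xi)/(1+\rho+2A\cos\xi)$ we get
\[
\cK=|D|-2P+\beta,\qquad P:=\frac{1-\rho^2}{|1-\rho Z|^2}=1+\frac{\rho Z}{1-\rho Z}+\frac{\rho}{Z-\rho}.
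\]
Since $P$ has period $\pi$, it suffices to treat frequencies in $\nu+2\mathbb Z$, for $\nu=\mu$ and $\nu=\mu+1$.

The Blaschke factor $b:=(Z-\rho)/(1-\rho Z)$ satisfies $Db=2Pb$. An orthogonal basis of the sector $\nu+2\mathbb Z$ is
\[
e_1:=\frac{e^{\im\nu\xi}}{1-\rho Z},\qquad e_2:=\frac{e^{\im\nu\xi}}{Z-\rho},\qquad b\,e^{\im(\nu+2j)\xi},\qquad \bar b\,e^{\im(\nu-2-2j)\xi},\qquad j\ge0 .
\]
The first and third families have nonnegative frequencies, and the other two have negative frequencies. The last two families are therefore eigenfunctions of $\cK$, with the positive eigenvalues $\nu+2j+\beta$ and $2-\nu+2j+\beta$. With $\gamma:=2\rho/(1-\rho^2)$, partial fractions give
\[
\cK e_1=(\nu-1-\gamma)e_1-\gamma e_2,\qquad \cK e_2=-\gamma e_1+(1-\nu-\gamma)e_2 .
\]
This block has determinant $-(\nu-1)^2$, and it has rank one when $\nu=1$. Finally, \eqref{conj} and \eqref{bern} give $|D|\tau=\beta\sinh\tau$. Differentiating, we find $\cK\tau'=0$.
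\end{proof}

\begin{proposition}\label{prop:index}
For $0<\mu<1$, the operator $\cS_\mu$ is invertible and has exactly two negative eigenvalues. The operator $\cS=\cS_0$ has kernel $\operatorname{span}\{n_h,n_v\}$ and at most one negative eigenvalue.
\end{proposition}

\begin{proof}
The equality of the last two expressions for $J^2\delta\cR$ in \eqref{local} is a linear differential identity in $(f,n)$. It thus holds for complex-valued $f,n$, with
\[
\delta\tau+\im\,\delta\theta=\frac{(z'(f+\im n))'}{z'},\qquad \delta\tau-\im\,\delta\theta=\frac{(\bar z'(f-\im n))'}{\bar z'} .
\]
Let $n$ have frequencies in $\mu+\mathbb Z$, and take $f=\sH n$. Then the first of these two functions has only negative frequencies, and the second only positive ones. Hence $\delta\theta=-\sH\delta\tau$, and \eqref{local} becomes
\[
\cS n=J\cK\,\delta\tau .
\]
Suppose that $\cS n=0$. By Lemma \ref{lem:K}, $\delta\tau=\alpha\tau'$ for a constant $\alpha$, which is zero unless $\mu=0$. Then $\delta\theta=\alpha\theta'$, so both $z'(f-\alpha+\im n)$ and $\bar z'(f-\alpha-\im n)$ are constant. For $\mu\ne0$ this forces $n=0$. For $\mu=0$ it gives $n\in\operatorname{span}\{u,\bar u\}$. Conversely, \eqref{local} with $\delta z=1$ and $\delta z=\im$ gives $\cS n_h=\cS n_v=0$.

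Fix $\mu\in(0,1)$. The self-adjoint elliptic operators $\cS_\mu$ depend continuously on $A\in[0,1)$ and are invertible. Their number of negative eigenvalues is therefore constant. At $A=0$ the eigenvalues are $k^2-|k|$ with $k\in\mu+\mathbb Z$, and exactly two of them are negative.

Let $\mathcal N$ be the negative spectral subspace of $\cS$. Since $\cS_\mu=T(\mu,0)$, formula \eqref{T12} gives $(\cS_\mu n_v,n_v)=-\beta\mu+\cO(\mu^2)$. The terms coupling $n_v$ to $\mathcal N$ are $\cO(\mu)$. For small $\mu>0$, it follows that $\cS_\mu$ is negative definite on $\mathcal N\oplus\operatorname{span}\{n_v\}$. Hence $\dim\mathcal N\le1$.
\end{proof}

\section{Matrix Representation near the Origin}

Put $U:=1/W$ and $G:=(z-\xi)u=2\im U$. We use the three real functions
\[
n_c:=-\frac1{1-\beta^2},\qquad n_s:=\imag G,\qquad n_r:=\re G .
\]
They come from a change of speed, a scaling and a rotation. The first two are even and the third is odd.

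\begin{lemma}\label{lem:corr}
We have $\cS n_c=\frac12(J^2-1)$, and
\begin{equation}\label{corr}
\cT_0n_h=-\cS(n_s+\beta n_c),\qquad \cT_1n_h=-2\cS n_c,\qquad \cT_0n_v=-\cS n_r,\qquad \cT_1n_v=0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{crapper} and \eqref{riccati}, $A\pa_Az=\im z'-\im$. Also $A\pa_A\beta=-(1-\beta^2)$. Differentiate \eqref{bern} in $A$ and discard the translation $-\im$. Then \eqref{local}, with $f=0$ and $n=1$, gives $\cS1=\frac12(1-\beta^2)(1-J^2)$. This is the first claim.

For periodic $n$, the definitions of $\cA$ and $\cT_0$ give
\begin{equation}\label{secular}
\cA(\xi n)-\beta(\xi\,\sH n)'=\xi\,\cS n+\cT_0n .
\end{equation}
The scaling $z\mapsto\alpha z(\xi/\alpha)$ has $\delta z=z-\xi z'$ and $\delta\cR=\kappa$. For this variation,
\[
f+\im n=\xi(u-1)+G=\xi(\sH n_h+\im n_h)+G .
\]
By \eqref{local}, \eqref{secular} and \eqref{conj}, we obtain $\cT_0n_h+\cS n_s=J^2\kappa=\frac\beta2(1-J^2)=-\beta\cS n_c$.

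The rotation $\delta z=\im z$ has $\delta\cR=0$ and $f+\im n=\xi(\sH n_v+\im n_v)+\im G$. In the same way it gives $\cT_0n_v+\cS n_r=0$.

Finally, \eqref{conj} and \eqref{nhnv} give
\[
\cT_1n_h=J^2(n_v-1)-\sH y'=1-J^2,\qquad \cT_1n_v=-J^2n_h+\sH x'=0 .\qedhere
\]
\end{proof}

The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:av}
We have $\fm=2\beta^{-2}-2$, $\ (\cS n_c,n_c)=-2\beta^{-3}$ and $(\cS n_c,n_s)=\fm$. Moreover
\[
Y_h:=\av{Jn_h^2}+(\cT_0n_h,n_s)=0,\qquad Y_v:=\av{Jn_v^2}+(\cT_0n_v,n_r)=2\beta-1 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:matrix}]
For $|s|<2$ and small $\mu$, the compression of $T$ to $(\ker\cS)^\perp$ is invertible. Let $R$ be its inverse, extended by zero on $\ker\cS$, and let $R_0$ be its value at $\mu=0$. Define
\[
\mathsf M_{ab}:=\big((T-TRT)n_b,n_a\big),\qquad a,b\in\{h,v\}.
\]
This Schur complement is singular exactly when $T$ has a kernel. It is analytic, and it is Hermitian for real parameters. Its expansion is $\mathsf M=\mu\mathsf M^{(1)}+\mu^2\mathsf M^{(2)}+\cO(\mu^3)$, with
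\[
\mathsf M^{(1)}_{ab}=(T_1n_b,n_a),\qquad \mathsf M^{(2)}_{ab}=\big((T_2-T_1R_0T_1)n_b,n_a\big).
\]
These entries are polynomials in $s$, so we may compute them for real $s$. By \eqref{T12} and Lemma \ref{lem:corr},
\[
T_1n_h=-\im\,\cS w,\quad w:=n_s+(\beta+2cs)n_c,\qquad\qquad T_1n_v=-\im\,\cS n_r-(c-s)(c-sJ^2).
\]
It follows that $\mathsf M^{(1)}=\operatorname{diag}(0,-(s-c)^2)$.

For the second order, note that $(|D|^{-1}y',y')=(|D|^{-1}x',x')=\fm$. By Lemmas \ref{lem:corr} and \ref{lem:av}, $(\cS n_s,n_s)=-(\cT_0n_h,n_s)-\beta\fm$. Therefore
\begin{align*}
\mathsf M^{(2)}_{hh}&=\av{Jn_h^2}-s^2\fm-(\cS w,w)\\
&=Y_h+\beta\fm-s^2\fm-2(\beta+2cs)\fm+2\beta^{-3}(\beta+2cs)^2=\mathsf p(s).
\end{align*}
At $s=c$ we have $T_1n_v=-\im\,\cS n_r$, and so
\[
\mathsf M^{(2)}_{vv}=\av{Jn_v^2}-\beta\fm-(\cS n_r,n_r)=Y_v-\beta\fm=\sigma,\qquad
\mathsf M^{(2)}_{hv}=(T_2n_v,n_h)-(\cS n_r,w)=0 .
\]
The last entry vanishes because $T_2$ and $\cS$ preserve parity. This proves \eqref{M}.
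\end{proof}

\section{Block-Decoupling and Spectral Analysis}

The roots of $\mathsf p$ are
\[
s_\pm=\frac{c\,\beta}{3+\beta^2}\Big(-2\beta\mp\im\sqrt{3(1-\beta^2)}\Big).
\]
They lie in the unit disc and are not real. In particular they differ from $c$, so the two diagonal entries of \eqref{M} can be decoupled.

\begin{proof}[Proof of Theorem \ref{thm:mod}]
Near $s_\pm$, the entry $\mathsf M_{vv}$ has size $\mu$. The condition $\det\mathsf M=0$ is then equivalent to
\[
0=\mu^{-2}\big(\mathsf M_{hh}-\mathsf M_{hv}\mathsf M_{vh}/\mathsf M_{vv}\big)=\mathsf p(s)+\cO(\mu).
\]
The implicit function theorem gives roots $s_\pm+\cO(\mu)$, which is \eqref{lambda1}.

Near $s=c$, the entry $\mathsf M_{hh}$ has size $\mu^2$. The condition is then equivalent to the vanishing of the analytic function
\begin{equation}\label{e}
\mathsf e(\mu,s):=\mathsf M_{vv}-\mathsf M_{vh}\mathsf M_{hv}/\mathsf M_{hh}=-\mu(s-c)^2+\mu^2\sigma+\cO(\mu^2|s-c|+\mu^3).
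\end{equation}
Put $s=c+\sqrt\mu\,t$. Then $\mu^{-2}\mathsf e=\sigma-t^2+\cO(\sqrt\mu)$ is analytic in $(\sqrt\mu,t)$ and real for real arguments. If $\sigma\ne0$, it has two simple roots $t=\pm\sqrt\sigma+\cO(\sqrt\mu)$, which are real when $\sigma>0$. This proves \eqref{lambda0}.

It remains to find the Krein signatures when $\sigma>0$. The function $\mathsf e$ is the Schur complement of $T$ with respect to $\mathcal Z:=\operatorname{span}\{n_h\}\oplus(\ker\cS)^\perp$. That is, for real $s$ we have $\mathsf e=(Tn,n)$, where $n=n(s)\in n_v+\mathcal Z$ is determined by $Tn\perp\mathcal Z$. Since $\pa_sn\in\mathcal Z$, we get $\pa_s\mathsf e=(\pa_sT\,n,n)$.

At a root of $\mathsf e$ we have $Tn=0$, and \eqref{phi} defines an eigenvector $h$. By \eqref{square}, \eqref{T} and \eqref{e},
\[
(\cB_\mu h,h)=(\cS_\mu n,n)+\mu^2s^2(|D_\mu|^{-1}J^2n,J^2n)=-s\,(\pa_sT\,n,n)=\pm2c\sqrt\sigma\,\mu^{3/2}+\cO(\mu^2).
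\]
So the two signatures are opposite.
\end{proof}

The remaining spectral statements follow by standard index arguments, as in \cite{GSS}. They rest on the Hamiltonian identity
\begin{equation}\label{ham}
(\cB_\mu\cL_\mu h,\tilde h)=-(\cB_\mu h,\cL_\mu\tilde h).
\end{equation}
By induction along Jordan chains, it shows that the generalized eigenspaces of $\lambda$ and $\tilde\lambda$ are $\cB_\mu$-orthogonal unless $\lambda+\overline{\tilde\lambda}=0$.

\begin{proof}[Proof of Theorem \ref{thm:count}]
By \eqref{square} and Proposition \ref{prop:index}, the form of $\cB_\mu$ is positive definite on a subspace of codimension two. Every subspace on which it is nonpositive therefore has dimension at most two. By \eqref{ham}, the form vanishes on the span of the generalized eigenvectors with $\re\lambda>0$. Hence $k(\mu)\le2$.

Let $\mu$ be small. If $A>A_c$, Theorem \ref{thm:mod} gives two distinct unstable eigenvalues, so $k(\mu)=2$. If $A<A_c$, it gives one unstable eigenvalue, and also a purely imaginary eigenvalue with an eigenvector of negative signature. Adding this eigenvector to the span above keeps the form nonpositive. Hence $k(\mu)+1\le2$, and $k(\mu)=1$.

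Finally, let $h$ be an eigenvector with $\re\lambda>0$. Then \eqref{square} and \eqref{phi} give
\[
0=(\cS_\mu n,n)+|\lambda|^2(|D_\mu|^{-1}J^2n,J^2n).
\]
By G\aa rding's inequality and interpolation, the first term is at least $-C\|n\|_{H^{-1/2}}^2$. The second is at least $C^{-1}|\lambda|^2\|n\|_{H^{-1/2}}^2$. Both bounds are uniform in $\mu\in(0,1)$, so $|\lambda|\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}(i)]
From \eqref{L},
\[
\cB_0(J^2n,\,c\sH n+r)=\big(J^{-2}(\cS n-cr'),\,|D|r\big).
\]
Put $h^0:=(J^2n_h,\,c\sH n_h)$ and $h^1:=(-2cJ^2n_c,\,-X)$. Lemmas \ref{lem:corr} and \ref{lem:av}, with \eqref{square}, give
\[
\cB_0h^0=0,\qquad \cB_0h^1=\cJ h^0,\qquad (\cB_0h^1,h^1)=4\beta(\cS n_c,n_c)+\fm=-2-6\beta^{-2}<0 .
\]
By \eqref{square} and Proposition \ref{prop:index}, the form of $\cB_0$ has at most one negative direction. It is therefore nonnegative on $\mathcal Y:=\{h:(\cB_0h,h^1)=0\}$. By the Cauchy--Schwarz inequality, it vanishes at $h\in\mathcal Y$ only if $\cB_0h=0$.

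Let $\cL_0h=\lambda h$ with $\lambda\ne0$ and $h\ne0$. Then
\[
\lambda(\cB_0h,h^1)=(\cJ\cB_0h,\cJ h^0)=(h,\cB_0h^0)=0 .
\]
So $h\in\mathcal Y$, and $(\cB_0h,h)>0$. Now \eqref{ham} with $\tilde h=h$ gives $\re\lambda=0$. If $h=(\cL_0-\lambda)\tilde h$ for some $\tilde h$, then \eqref{ham} would give $(\cB_0h,h)=0$. Hence $\lambda$ is semisimple.
\end{proof}

\section{Nonlinear Stability}\label{sec:nonlin}

From now on $(W,\psi)$ is an arbitrary point of the energy space $\cX$. This space consists of the functions $W=1+\sum_{k\ge1}W_ke^{-\im k\xi}$ in $L^2$ and the real functions $\psi$, modulo constants, with $\|\psi\|_{1/2}<\infty$. Let $(W^2)_k$ be the coefficient of $e^{-\im k\xi}$ in $W^2$. Then
\[
\Lambda=\sum_{k\ge1}|W_k|^2,\qquad \fm=\frac12\sum_{k\ge1}\frac{|(W^2)_k|^2}k .
\]
For complex $r$ with $|r|<1$, put $W^{(r)}:=1+2\sum_{k\ge1}r^ke^{-\im k\xi}$. This is a translate of $W_{|r|}$, the Crapper profile with $A=|r|$.

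\begin{lemma}\label{lem:iso}
The deficit $\fd:=\Lambda(\Lambda+4)-2\fm$ is nonnegative. Moreover, there is $r\in\mathbb C$ with
\[
|r|^2\le\frac\Lambda{\Lambda+4},\qquad \|W-W^{(r)}\|_{L^2}\le\frac{\sqrt\fd}{1-|r|}.
\]
\end{lemma}

\begin{proof}
Put $a_0:=1$, $a_k:=W_k/2$ for $k\ge1$, and $b_{k,j}:=a_ja_{k-j}$. Then
\[
(W^2)_k=4\sum_{j=1}^kb_{k,j},\qquad 16\sum_{k\ge1}\sum_{j=1}^k|b_{k,j}|^2=\Lambda(\Lambda+4).
\]
Let $b_k^*$ be the mean of $b_{k,1},\dots,b_{k,k}$. Subtracting, we obtain
\[
\fd=16\sum_{k\ge1}\sum_{j=1}^k|b_{k,j}-b^*_k|^2\ge0 .
\]

Let $p_i:=a_{i+1}$ for $i\ge0$, and let $ra$ be the orthogonal projection of $p$ onto $a$ in $\ell^2$. Then $|r|^2\le\|p\|^2/\|a\|^2=\Lambda/(\Lambda+4)$. Lagrange's identity and $b_{k,0}=b_{k,k}$ give
\[
2\|a\|^2\|p-ra\|^2=\sum_{i,j\ge0}|a_{i+1}a_j-a_ia_{j+1}|^2=\sum_{k\ge1}\sum_{i=0}^{k-1}|b_{k,i+1}-b_{k,i}|^2\le\frac\fd4 .
\]
Since $\|a\|\ge1$, we get $\|p-ra\|^2\le\fd/8$. Finally,
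\[
a_k-r^k=\sum_{i<k}r^{k-1-i}(p_i-ra_i),
\]
and Young's inequality completes the proof.
\end{proof}

The map $W\mapsto X$ is a polynomial of degree two. By the lemma it is bounded on bounded sets for the norm $\|\cdot\|_{1/2}$. It is therefore smooth, and Lipschitz on bounded sets. So are $E$, $I$ and $\fm$ as functions on $\cX$.

The Crapper wave has $\Lambda_A=2\beta^{-1}-2$ and $\fm_A=2\beta^{-2}-2$, so its deficit is zero. Its momentum $I_A=c\,\fm_A$ increases from $0$ to $\infty$ with $A$, with positive derivative. Let $A(I)$ be the inverse function, and let $E_*(I)$ be the energy of the wave $A(I)$. For states with $I>0$, define
\[
\cE:=E-E_*(I).
\]

\begin{proposition}\label{prop:coer}
We have $\cE\ge0$. If $\cE\le1$ and $I$ lies in a compact subset of $(0,\infty)$, then $d_{A(I)}(W,\psi)^2\le C\cE$, where $C$ depends only on that subset.
\end{proposition}

\begin{proof}
The function $F_I(\Lambda):=\Lambda+I^2/(\Lambda(\Lambda+4))$ has positive second derivative on $(0,\infty)$. For $A=A(I)$,
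\[
F_I'(\Lambda_A)=1-\frac{I^2(2\Lambda_A+4)}{4\fm_A^2}=0,\qquad F_I(\Lambda_A)=\Lambda_A+\tfrac12\beta\fm_A=E_*(I).
\]
Splitting $\psi$ into its projection on $X$ and a remainder, we obtain the identity
\begin{equation}\label{sos}
\cE=\frac12\Big\|\psi-\frac I\fm X\Big\|_{1/2}^2+\frac{I^2\,\fd}{2\fm\,\Lambda(\Lambda+4)}+\big(F_I(\Lambda)-F_I(\Lambda_A)\big).
\end{equation}
Each of the three terms is nonnegative.

Under the stated assumptions $E$ is bounded. Hence $\Lambda$ and $\fm$ are bounded above, and $\fm\ge I^2/(2E)$ is bounded below. So \eqref{sos} gives
\[
\Big\|\psi-\frac I\fm X\Big\|_{1/2}^2+\fd+(\Lambda-\Lambda_A)^2\le C\cE .
\]
By Lemma \ref{lem:iso}, $\|W-W^{(r)}\|_{L^2}\le C\sqrt\cE$, with $|r|$ bounded away from $1$. It follows that the number $\|W^{(r)}-1\|_{L^2}=2|r|(1-|r|^2)^{-1/2}$ is within $C\sqrt\cE$ of $\sqrt{\Lambda_A}=2A(1-A^2)^{-1/2}$. Hence $\big||r|-A\big|\le C\sqrt\cE$, and $W$ is within $C\sqrt\cE$ of a translate of $W_A$.

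The function $(I/\fm)X$ is Lipschitz in $W$, and it equals $\psi_A$ at $W_A$. So $\psi$ is within $C\sqrt\cE$ of the same translate of $\psi_A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}(ii) and (iii)]
Statement (ii) is contained in Proposition \ref{prop:coer}.

For (iii), let $d_0$ be the initial value of $d_A$. The function $\cE$ is smooth, nonnegative and translation invariant, and it vanishes at $(W_A,\psi_A)$. For small $d_0$ we thus have $\cE\le Cd_0^2$ and $|I-I_A|\le Cd_0$ at $t=0$. Both bounds persist, because $E$ and $I$ are conserved. Proposition \ref{prop:coer} then gives, at every time,
\[
d_A\le d_{A(I)}+C|A(I)-A|\le Cd_0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:g}]
With gravity, the conserved energy is $E+gV$, where
\[
V:=\tfrac12\av{y^2x'}-\tfrac12\av{yx'}^2 .
\]
Traveling waves are critical points of $E+gV$ at fixed $I$, see \cite{BO}. The functional $V$ is invariant under vertical translations. It is a continuous polynomial in $W\in L^2$, because $x'\in L^1$ and $y-\av y\in L^\infty$ are continuous quadratic functions of $W$.

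Replace each state near the orbit of $(W_A,\psi_A)$ by its unique translate whose first coefficient $W_1$ is real and negative. On this slice $dI\ne0$, and the Crapper waves form a smooth curve parametrized by $I$. Choose smooth coordinates $(I,\zeta)$ near $(W_A,\psi_A)$, with $\zeta$ in a Hilbert space, in which this curve is $\{\zeta=0\}$.

If a state in the slice is within $d$ of the translate by $a\in[-\pi,\pi]$ of a Crapper wave, comparing first coefficients gives $|a|\le Cd$. Proposition \ref{prop:coer} thus yields $\cE\ge C^{-1}\|\zeta\|^2$. It follows that $\pa_\zeta^2(\cE+gV)$ is uniformly positive definite on a fixed ball, for all small $g$.

The wave $(W_g,\psi_g)$ has coordinates $(I_g,\zeta_g)$ near the center of this ball, and it is critical in $\zeta$. On the ball, therefore,
\[
\|\zeta-\zeta_g\|^2\le C\big((\cE+gV)(I,\zeta)-(\cE+gV)(I_g,\zeta_g)\big)+C|I-I_g| .
\]
The right-hand side is conserved, and it is $\cO(\delta)$ for data within $\delta$ of the orbit of $(W_g,\psi_g)$. By continuity in time, for small $\delta$ the solution never leaves the ball. It stays within $\cO(\sqrt\delta)$ of that orbit.
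\end{proof}

\appendix
\section{Averages over a Crapper Wave}\label{app}

We prove Lemma \ref{lem:av}. For $k\ge1$, the coefficients of $e^{-\im k\xi}$ in $W$, $W^2$, $U$ and $u=U^2$ are $2(-A)^k$, $4k(-A)^k$, $2A^k$ and $4kA^k$ respectively. All four functions have mean $1$. Parseval's identity gives
\begin{gather*}
\fm=\frac{8A^2}{(1-A^2)^2}=\frac2{\beta^2}-2,\qquad \av J=\av{J^{-1}}=\frac2\beta-1,\qquad \av{J^2}-1=\frac{4(1-\beta^2)}{\beta^3},\\
\av{Ju}=\av{\overline WU}=2\beta-1,\qquad \av{J^2U}=\av{W\overline W^2}=1+\fm,\qquad \av{\overline Uu}=1+\fm .
\end{gather*}
Since $\cS n_c=\frac12(J^2-1)$ and $n_s=2\re U$, we get $(\cS n_c,n_c)=-2\beta^{-3}$ and $(\cS n_c,n_s)=\fm$.

For $Y_h$ and $Y_v$, an integration by parts gives
\[
\av{f_2\,\cT_0f_1}=\av{J(f_1f_2'-f_1'f_2)}-\beta\av{f_2\,\sH f_1}.
\]
By \eqref{riccati}, $G'=u-1$ and $u'=\im U(1-u)$. Also $\sH u=\im(u-1)$. Hence
\[
u^2+uG'-u'G=u,\qquad J\big(|u|^2+u\overline G'-u'\overline G\big)=2J^{-1}-Ju-2+2u,
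\]
while $\av{G\,\sH u}=0$ and $\av{\overline G\,\sH u}=2\fm$. Recalling that $u=n_v+\im n_h$ and $G=n_r+\im n_s$, we obtain
\begin{align*}
Y_v-Y_h&=\re\av{Ju^2+G\,\cT_0u}=\av{Ju}=2\beta-1,\\
Y_v+Y_h&=\re\av{J|u|^2+\overline G\,\cT_0u}=\frac4\beta-2\beta-1-2\beta\fm=2\beta-1 .
\end{align*}
Thus $Y_h=0$ and $Y_v=2\beta-1$. \qed

\end{document}
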